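\documentclass[10pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb, enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\wM}{\widehat{M}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lem}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Characteristic numbers almost determine the periods\\ of holonomy $\Gtwo$ metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study which cohomology classes of a compact holonomy $\Gtwo$ manifold contain a torsion-free $\Gtwo$ structure. If $b_3\neq 2$ and the universal cover has $b_2=0$, these are exactly the classes that pair negatively with the first Pontryagin class, apart from at most finitely many rays up to diffeomorphism. For arbitrary $b_2$, under a similar dimension condition, the answer for an irrational class depends only on its pairings with $p_1$ and with products of degree $2$ classes. The proof combines a surgery construction of diffeomorphisms with a density argument.
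\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

The classical topological restrictions on a compact manifold $(M,\varphi)$ with holonomy $\Gtwo$ are collected by D. D. Joyce in \cite[Section 10.2]{Joyce}. The manifold is spin, its fundamental group is finite, and the class $[\varphi]\in H^3(M,\R)$ satisfies
\begin{equation}\label{eqn:joyce}
[\varphi]\cdot p_1(M)<0, \qquad [\varphi]\cdot x^2<0 \quad \mbox{for every } 0\neq x\in H^2(M,\R).
\end{equation}
Here $M$ is oriented by $\varphi$, and $a\cdot d=\la a\cup d,[M]\ra$. A basic problem is to decide whether this list is complete.

Formality was for a long time the main candidate for a further restriction. It holds for K\"ahler manifolds \cite{DGMS}, it was conjectured for all special holonomies in \cite{AK}, and a weak form of it holds for $\Gtwo$ manifolds \cite{CKT}. L. Mart\'in-Merch\'an disproved the conjecture in \cite{MM1} with a holonomy $\Gtwo$ example, and Y. Bazaikin has since given one with holonomy $\mathrm{Spin}(7)$ \cite{Bazaikin}. Manifolds with closed $\Gtwo$ structures that satisfy all the known restrictions are constructed in \cite{MM2}.

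The problem has two parts: which manifolds carry a torsion-free $\Gtwo$ structure, and which cohomology classes contain one. This paper is about the second. Fix an orientation of $M$ and let
$$
\cP=\{[\varphi], \quad \varphi \mbox{ is a torsion-free } \Gtwo \mbox{ structure inducing the orientation}\}\subset H^3(M,\R)
$$
be the image of the period map. Joyce proved that the period map is a local diffeomorphism \cite[Theorem 10.4.4]{Joyce}, so $\cP$ is an open cone. It plays the role that the K\"ahler cone has in Yau's theorem; see the discussions in \cite{Donaldson, HM}. As far as we know, $\cP$ had not been determined, even up to a set of measure zero, for any known manifold with holonomy $\Gtwo$.

We denote the universal cover by $q\colon \wM\to M$, and we always assume that $\cP\neq\emptyset$. Our first result says that, when there are no degree $2$ classes, the first inequality in \eqref{eqn:joyce} is essentially the only condition.

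\begin{theorem}\label{theo:half-space}
Let $M$ be a compact manifold with holonomy $\Gtwo$ such that $b_2(\wM)=0$ and $b_3(M)\neq 2$. There is a constant $C$ with the following property. Every $a\in H^3(M,\R)$ with $a\cdot p_1(M)<0$ contains a torsion-free $\Gtwo$ structure, unless $a$ is a positive multiple of an integral class $u$ with $|u\cdot p_1(M)|\leq C$. Up to diffeomorphisms of $M$, the set $\cP$ differs from the half-space $\{a\cdot p_1(M)<0\}$ by at most finitely many rays.
\end{theorem}

This applies, for instance, to the $2$-connected twisted connected sums of \cite{CHNP}. We call a class \emph{irrational} if it is not a real multiple of an integral class. On the manifolds of Theorem \ref{theo:half-space}, a closed $\Gtwo$ structure with irrational class is therefore cohomologous to a torsion-free one with the same orientation if and only if it pairs negatively with $p_1(M)$.

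In general, let $q_!\colon H^4(\wM,\R)\to H^4(M,\R)$ be the transfer, so that $a\cdot q_!(y)=q^*(a)\cdot y$. We define
\begin{equation}\label{eqn:D}
D=\la\, p_1(M),\ q_!(x\cup y), \quad x,y\in H^2(\wM,\R)\,\ra\subset H^4(M,\R).
\end{equation}
The cup product gives a surjection $\chi\colon H^3(M,\R)\to D^*$, and we refer to $\chi(a)$ as the \emph{characteristic numbers} of $a$. These are the quantities that appear in \eqref{eqn:joyce}, applied to $\wM$. Set $P=\ker\chi$ and $\cK=\chi(\cP)$. The latter is an open cone in $D^*$.

\begin{theorem}\label{theo:main}
Let $M$ be a compact manifold with holonomy $\Gtwo$ such that $\dim P\neq 1$.
\begin{enumerate}
\item An irrational class $a$ lies in $\cP$ if and only if $\chi(a)\in\cK$.
\item If $K\subset\cK$ is compact, the classes $a\notin\cP$ with $\chi(a)\in\R_{>0}K$ form finitely many rays, up to orientation-preserving diffeomorphisms of $M$.
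\end{enumerate}
Both statements remain true if, in the definition of $\cP$ and $\cK$, we only allow structures homotopic to a given torsion-free one.
\end{theorem}

Thus any further condition on an irrational period, whether it comes from Massey products or from elsewhere, can be expressed in terms of its characteristic numbers. The theorem covers the non-formal manifold of \cite{MM1}. For the first example that Joyce constructed \cite{J1}, we also determine $\cK$.

\begin{theorem}\label{theo:joyce}
Let $M$ be Joyce's resolution of $T^7/\Z_2^3$ with $(b_2,b_3)=(12,43)$. An irrational class contains a torsion-free $\Gtwo$ structure inducing the given orientation if and only if it satisfies the inequalities \eqref{eqn:joyce}.
\end{theorem}

The proofs rest on two facts.
\begin{enumerate}
\item If $p\in P$ and $z\in H_3(M)$ are integral and $\la p,z\ra=0$, a power of the shear $a\mapsto a+\la a,z\ra p$ is induced by a diffeomorphism. This holds regardless of whether $M$ is formal.
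\item Under these shears, the orbit of an irrational class is dense in its fiber of $\chi$. The orbit of a rational class with large denominator is almost dense.
\end{enumerate}

The idea of describing periods through the dynamics of the mapping class group is due to M. Kapovich, who used it in \cite{Kapovich} to reprove O. Haupt's theorem on abelian differentials \cite{Haupt}. Related arguments in hyperk\"ahler geometry appear in \cite{Verbitsky, AV}. For $2$-connected manifolds, the existence of diffeomorphisms inducing the shears also follows from the classification of D. Crowley and J. Nordstr\"om \cite{CN2}, and in the simply connected case it can be approached through D. Sullivan's arithmeticity theorem \cite{Sullivan}. We give a direct construction, which works for any finite fundamental group and controls the homotopy class of the $\Gtwo$ structure.

The method has clear limits. The structures that we find are pull-backs of small deformations of given ones, so we obtain no new isometry classes, and we do not describe the periods of a single connected component of the space of torsion-free structures. We do not know whether the exceptional rays really occur, and we do not settle which manifolds admit holonomy $\Gtwo$ metrics.

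In section \ref{sec:shears} we construct the diffeomorphisms. In section \ref{sec:periods} we study their orbits, prove Theorems \ref{theo:half-space} and \ref{theo:main}, and work out the examples.

\section{Diffeomorphisms that shear the cohomology}\label{sec:shears}

Throughout this section, $M$ is a closed connected oriented $7$-manifold with finite fundamental group $G$, and $\Lambda=\Z[G]$. The subspaces $D$ and $P$ are defined as in section \ref{sec:introduction}, and both are defined over $\Q$. Our goal is the following.

\begin{proposition}\label{prop:shear}
Let $p\in P\cap H^3(M,\Q)$ and $z\in H_3(M,\Q)$ satisfy $\la p,z\ra=0$. There are an integer $N\geq 1$ and an orientation-preserving diffeomorphism $f$ of $M$ such that
$$
f^*(a)=a+N\la a,z\ra\, p, \qquad a\in H^3(M,\R).
$$
In addition, if $\varphi$ is a $\Gtwo$ structure on $M$, then $f^*\varphi$ is homotopic to $\varphi$.
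\end{proposition}

We represent $z$ and the Poincar\'e dual of $p$ by spheres. We then use them to perform two surgeries on $M\times[0,1]$, and show that the result is a product.

\subsection{Spherical classes}

We write $\lambda$ for intersection numbers with values in $\Lambda$. The coefficient of $g\in G$ is the ordinary intersection number of a lift of the first cycle with the $g$-translate of a lift of the second.

\begin{lem}\label{lem:spheres}
There are an embedding $\zeta\colon S^3\to M$ with trivial normal bundle and a map $\sigma\colon S^4\to M$ such that
\begin{enumerate}
\item In rational homology, $[\zeta]$ and $[\sigma]$ are positive integer multiples of $z$ and $PD(p)$ respectively.
\item We have $\la p_1(M),[\sigma]\ra=0$ and $\lambda(\sigma,\zeta)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The map $q_*$ is onto in rational homology, and $\pi_3(\wM)\to H_3(\wM,\Z)$ is onto by the Hurewicz theorem. Hence a positive multiple of $z$ is represented by $\zeta=q\circ\widehat{\zeta}$, where $\widehat\zeta\colon S^3\to\wM$. By general position we can assume that $\zeta$ is an embedding. Its normal bundle is trivial because $\pi_2(\mathrm{SO}(4))=0$.

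The dual of the rational Hurewicz map of $\wM$ sends a cohomology class to the linear part of a representative in the minimal model \cite[Section 13]{FHT}. This model has no generators of degree $1$, so its decomposable elements of degree $4$ are sums of products of degree $2$ generators. Therefore, a class in $H_4(\wM,\Q)$ has a spherical multiple if and only if all the products $x\cup y$, with $x,y\in H^2(\wM,\Q)$, vanish on it. This is the case for $PD(q^*p)$, since
$$
q^*(p)\cdot(x\cup y)=p\cdot q_!(x\cup y)=0.
$$
Choose $\widehat\sigma\colon S^4\to\wM$ representing $\ell\, PD(q^*p)$ rationally, with $\ell\geq1$, and let $\sigma=q\circ\widehat\sigma$. Then $[\sigma]=\ell\,|G|\,PD(p)$. This class pairs trivially with $p_1(M)$ because $p\in P$. Finally, for every $g\in G$,
$$
\widehat\sigma\cdot g\widehat\zeta=\pm\ell\,\la q^*p,[g\widehat\zeta\,]\ra=\pm\ell\,\la p,[\zeta]\ra=0 . \qedhere
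$$
\end{proof}

\subsection{Two surgeries}\label{sec:surgeries}

Let $X=M\times[0,1]$, and denote its boundary components by $M_0$ and $M_1$. We frame the sphere $\zeta\times\{1/2\}$ by a framing of $\zeta$ together with the direction of the interval. Choose a corresponding tubular neighborhood $S^3\times D^5$ inside $M\times(1/4,3/4)$, and set
$$
X^\circ=X-\mathrm{Int}(S^3\times D^5), \qquad W=X^\circ\cup_{S^3\times S^4}(D^4\times S^4).
$$
The manifold $W$ contains the sphere $S=\{0\}\times S^4$, which has trivial normal bundle. It also contains a $4$-disk $\Delta$ with boundary $\zeta\times\{0\}\subset M_0$, formed by the vertical cylinder that joins this sphere to $S^3\times S^4$ and a disk $D^4\times\{\mathrm{pt}\}$. The disk $\Delta$ meets $S$ transversely at one point.

All our surgeries are along spheres of dimension and codimension at least $3$. Hence the inclusion of either boundary component $M_i$ induces an isomorphism on fundamental groups for each manifold below.

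Place $\sigma$ in the level set $M\times\{1/8\}\subset W$, and consider the class $\Sigma=S+\sigma\in\pi_4(W)$.

\begin{lem}\label{lem:embedding}
We have $\lambda(\Sigma,S)=0$ and $\lambda(\Sigma,\Delta)\in\pm G$. The class $\Sigma$ is represented by an embedded sphere with trivial normal bundle.
\end{lem}
\begin{proof}
The spheres $S$ and $\sigma$ are disjoint, and each can be pushed off itself; for $\sigma$, we move it to a nearby level set. Thus $\lambda(\Sigma,S)=\lambda(\Sigma,\Sigma)=0$. The disk $\Delta$ crosses $M\times\{1/8\}$ along $\zeta$, so $\lambda(\sigma,\Delta)=0$ by Lemma \ref{lem:spheres}. It follows that $\lambda(\Sigma,\Delta)=\lambda(S,\Delta)\in\pm G$.

Represent $\Sigma$ by a generic immersion. By \cite[Theorem 5.2]{Wall}, its self-intersection number $\mu\in\Lambda/\la g-g^{-1}\ra$ satisfies
$$
\lambda(\Sigma,\Sigma)=\mu+\overline\mu+e,
$$
where $e\in\Z$ is the normal Euler number, and the immersion is regularly homotopic to an embedding if $\mu=0$. The left hand side vanishes, so $\mu$ is an integer multiple of $1\in G$. Adding local double points makes $\mu=0$ without changing the homotopy class. We obtain an embedded sphere with $e=0$. The Pontryagin number of its normal bundle is
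$$
\la p_1(W),[\Sigma]\ra=\la p_1(W),[S]\ra+\la p_1(M),[\sigma]\ra=0 .
$$
Oriented rank $4$ bundles over $S^4$ are determined by their Euler and Pontryagin numbers, so this bundle is trivial.
\end{proof}

We keep the notation $\Sigma$ for the embedded sphere, choose a tubular neighborhood $S^4\times D^4$ of it in the interior of $W$, and define
$$
W^\circ=W-\mathrm{Int}(S^4\times D^4), \qquad W'=W^\circ\cup_{S^4\times S^3}(D^5\times S^3).
$$
Let $\Sigma'=S^4\times\{\mathrm{pt}\}\subset\partial W^\circ$ be a parallel copy of $\Sigma$. It bounds a disk in $W'$.

\begin{lem}\label{lem:product}
There is a diffeomorphism $M\times[0,1]\to W'$ that is the identity on $M_0$.
\end{lem}
\begin{proof}
In this proof, homology has coefficients in $\Lambda$. Each of the pairs $(X,X^\circ)$, $(W,X^\circ)$, $(W,W^\circ)$ and $(W',W^\circ)$ consists of two relative cells. One is a disk of dimension $5$, $4$, $4$ and $5$ respectively, and the other has dimension $8$. These cells give bases of the relative homology, for which the torsion of each pair vanishes. We examine four triples.

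\emph{The triple $(X,X^\circ,M_0)$.} Since $H_*(X,M_0)=0$, the module $H_*(X^\circ,M_0)$ is free on $\{\mathrm{pt}\}\times S^4$ in degree $4$ and $S^3\times S^4$ in degree $7$.

\emph{The triple $(W,X^\circ,M_0)$.} The boundary of the $8$-cell is $S^3\times S^4$, and the $4$-cell is the image of $\Delta$. Hence $H_*(W,M_0)$ is concentrated in degree $4$, with basis $(S,\Delta)$.

\emph{The triple $(W,W^\circ,M_0)$.} The map $H_4(W,M_0)\to H_4(W,W^\circ)=\Lambda$ is the intersection with $\Sigma$. By Lemma \ref{lem:embedding}, it sends $S$ to $0$ and $\Delta$ to an element of $\pm G$. Therefore $H_4(W^\circ,M_0)$ maps isomorphically onto $\Lambda S$. The image of $\Sigma'$ is $S$, because $\sigma$ is homotopic into $M_0$. We conclude that $H_*(W^\circ,M_0)$ is free on $\Sigma'$ in degree $4$ and $S^4\times S^3$ in degree $7$.

\emph{The triple $(W',W^\circ,M_0)$.} The boundaries of the two cells are $\Sigma'$ and $S^4\times S^3$. Thus $H_*(W',M_0)=0$.

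It follows that $M_0\to W'$ is a homotopy equivalence, and by duality so is $M_1\to W'$. In the four long exact sequences, every basis element is sent to zero or to a basis element multiplied by an element of $\pm G$. By the multiplicativity of Whitehead torsion \cite[Theorem 3.2]{Milnor}, the torsions of $(X^\circ,M_0)$, $(W,M_0)$, $(W^\circ,M_0)$ and $(W',M_0)$ vanish in turn. The $s$-cobordism theorem gives the result.
\end{proof}

\subsection{The induced diffeomorphism}

The product structure of $W'$ determines an orientation-preserving diffeomorphism $h\colon M=M_1\to M_0=M$. For $Q\in H_4(M,\Z)$, write $Q_i$ for the corresponding class in $M_i$. Then $h_*$ is characterized by the equality $Q_1=(h_*Q)_0$ in $H_4(W',\Z)$.

\begin{proof}[Proof of Proposition \ref{prop:shear}]
The chain $Q\times[0,1]$ meets $\zeta\times\{1/2\}$ with intersection number $\pm Q\cdot[\zeta]$. Removing a normal $5$-disk at each intersection point, we obtain
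$$
Q_1-Q_0=\epsilon\,(Q\cdot[\zeta])\,[S]=\epsilon\,(Q\cdot[\zeta])\,([\Sigma']-[\sigma]_0) \qquad \mbox{in } H_4(W,\Z),
$$
where the sign $\epsilon$ does not depend on $Q$. The first and the last expressions are represented in $W^\circ$. The map $H_4(W^\circ,\Z)\to H_4(W,\Z)$ is injective because $H_5(W,W^\circ;\Z)=0$, so they already agree in $W^\circ$. Since $\Sigma'$ bounds in $W'$, we deduce
$$
h_*Q=Q-\epsilon\,(Q\cdot[\zeta])\,[\sigma].
$$
We have $[\sigma]\cdot[\zeta]=0$, so $h^{-1}$ acts by the same formula with the opposite sign. By Poincar\'e duality and Lemma \ref{lem:spheres}, one of $h$ and $h^{-1}$ acts on $H^3(M,\R)$ as stated. We call it $f$.

Now let $\varphi$ be a $\Gtwo$ structure on $M$. Its spin structure extends over $X$ and over the traces of both surgeries, as these attach handles of index $4$ and $5$. Hence it is preserved by $f$. For a spin diffeomorphism $f$, the structures $\varphi$ and $f^*\varphi$ are homotopic if and only if the $\widehat A$-genus of the mapping torus of $f$ vanishes \cite[Section 1]{CN1}. Up to orientation, this mapping torus is obtained from $W'$ by identifying $M_0$ with $M_1$. It is therefore the result of two surgeries on $M\times S^1$, and all its Pontryagin numbers are zero.
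\end{proof}

\section{The image of the period map}\label{sec:periods}

\subsection{Orbits of the shears}

Let $n=b_3(M)$ and $k=\dim P$. Inequality \eqref{eqn:joyce} shows that $D\neq0$, so $k<n$. Choose a basis $e_1,\dots,e_n$ of the lattice of integral classes in $H^3(M,\R)$ such that $e_1,\dots,e_k$ span $P$, and write $a=\sum a_ie_i$. In these coordinates $\chi(a)$ is identified with $(a_{k+1},\dots,a_n)$. We use the maximum norm throughout.

Apply Proposition \ref{prop:shear} with $p=e_i$ and with $z$ the $j$-th element of the dual basis, where $i\leq k$ and $j\neq i$. After passing to powers, we find an integer $m\geq1$ such that all the maps
\begin{equation}\label{eqn:moves}
a\longmapsto a+m\,a_j\,e_i, \qquad 1\leq i\leq k, \quad 1\leq j\leq n, \quad j\neq i,
\end{equation}
are induced by diffeomorphisms that preserve the orientation and each homotopy class of $\Gtwo$ structures. Let $\Gamma$ be the group that these maps generate. It preserves the fibers of $\chi$.

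Given real numbers $t_1,\dots,t_r$, not all zero, we denote by $\delta(t_1,\dots,t_r)$ the infimum of the positive elements of $\Z t_1+\dots+\Z t_r$. We abbreviate $\delta(a)=\delta(a_1,\dots,a_n)$. If $a$ is irrational then $\delta(a)=0$. Otherwise $a/\delta(a)$ is integral.

\begin{lem}\label{lem:orbits}
Assume that $k\geq2$. For all $R,\varepsilon>0$ there is $\eta>0$ with the following property. If $0<\|\chi(a)\|\leq R$ and $\delta(a)\leq\eta$, then for every $a'$ with $\chi(a')=\chi(a)$ there is $\gamma\in\Gamma$ such that $\|\gamma a-a'\|<\varepsilon$.
\end{lem}
\begin{proof}
Let $c$ be a non-zero coordinate of $\chi(a)$. For $t\in\R$, let $d(t)$ be the denominator of $t/c$, with $d(t)=\infty$ if $t/c\notin\Q$. Then $\delta(c,t)=|c|/d(t)$. Choose an index $l$ for which $d(a_l)$ is maximal. If $d(a_l)$ is finite, $\delta(a)$ is $|c|$ divided by the least common multiple of the numbers $d(a_j)$, and so $\delta(a)\geq|c|/d(a_l)^n$. Hence, in all cases,
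$$
\delta(c,a_l)\leq |c|^{1-1/n}\,\delta(a)^{1/n}\leq\theta, \qquad \mbox{where } \theta=R^{1-1/n}\eta^{1/n}.
$$
Pick $t\in m(\Z c+\Z a_l)$ with $0<t\leq m\theta$. The maps \eqref{eqn:moves} allow us to add any multiple of $t$ to a coordinate $a_i$ with $i\leq k$ and $i\neq l$, without changing the other coordinates. We use them to bring each such $a_i$ within $m\theta$ of $a_i'$. If $l>k$, no coordinate remains to be moved.

Suppose that $l\leq k$. Since $k\geq2$, there is an index $i\leq k$ different from $l$. In the previous step we can give $a_i$ either of two values $s$ and $s+t$ with $s\leq a_i'<s+t$. If $d(s)$ and $d(s+t)$ are both finite, then
$$
\frac{t}{|c|}\geq\frac{1}{d(s)\,d(s+t)} .
$$
Therefore, for one of the two values we have $\delta(c,a_i)\leq\sqrt{|c|\,t}\leq\sqrt{Rm\theta}$. We choose that value. Adding an element of $m(\Z c+\Z a_i)$ to $a_l$, we bring this last coordinate within $m\sqrt{Rm\theta}$ of $a_l'$.

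It suffices to take $\eta$ so small that $m\theta<\varepsilon$ and $m\sqrt{Rm\theta}<\varepsilon$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{theo:main}]
If $k=0$ then $\chi$ is injective and there is nothing to prove, so we assume $k\geq2$. The set $\cP$ is invariant under positive scalings and under $\Gamma$, and it is open by \cite[Theorem 10.4.4]{Joyce}. These three properties also hold when we fix the homotopy class of the structures, by Proposition \ref{prop:shear} and because nearby $\Gtwo$ structures are homotopic. Apart from \eqref{eqn:joyce}, which gives $0\notin\cK$, we use nothing else about $\cP$.

Let $K\subset\cK$ be compact, and let $R$ be a bound for its norm. Each point of $K$ is the image under $\chi$ of the center of an open cube contained in $\cP$. The images of finitely many of these cubes cover $K$. Hence there is $\varepsilon>0$ such that, for every $v\in K$, the set $\cP\cap\chi^{-1}(v)$ contains an open ball of radius $\varepsilon$ of the fiber $\chi^{-1}(v)$. Let $\eta$ be the constant provided by Lemma \ref{lem:orbits}. If $\chi(a)\in K$ and $\delta(a)\leq\eta$, the $\Gamma$-orbit of $a$ meets that ball. Therefore,
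\begin{equation}\label{eqn:criterion}
\chi(a)\in K \ \mbox{ and } \ \delta(a)\leq\eta \quad\Longrightarrow\quad a\in\cP .
\end{equation}
If $a$ is irrational and $\chi(a)\in\cK$, we apply \eqref{eqn:criterion} with $K=\{\chi(a)\}$ and obtain $a\in\cP$. The converse is the definition of $\cK$. This proves the first statement.

For the second, let $a\notin\cP$ be scaled so that $\chi(a)\in K$. By \eqref{eqn:criterion} we have $\delta(a)>\eta$. Then $u=a/\delta(a)$ is integral and
\begin{equation}\label{eqn:height}
0<\|\chi(u)\|\leq R/\eta .
\end{equation}
This leaves finitely many possibilities for $\chi(u)$. If $c$ is a non-zero coordinate of $\chi(u)$, the maps \eqref{eqn:moves} reduce $u_1,\dots,u_k$ modulo $mc$. Thus the classes $u$ lie in finitely many $\Gamma$-orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:half-space}]
Here $D=\R\, p_1(M)$, so $k=b_3(M)-1\neq1$, and we can identify $\chi(a)$ with $a\cdot p_1(M)$. The cone $\cK\subset\R$ is non-empty and it is contained in $\R_{<0}$ by \eqref{eqn:joyce}. Hence $\cK=\R_{<0}$. If $k=0$, then $\cP$ is the whole half-line. Otherwise we apply the previous proof with $K=\{-1\}$. The constant $C$ is given by \eqref{eqn:height}, and the last assertion is the second statement of Theorem \ref{theo:main}.
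\end{proof}

\begin{remark}
A weaker conclusion holds without any assumption on $k$. If $\chi(a)\in\cK$ and the coordinates of $\chi(a)$ generate a dense subgroup of $\R$, the maps \eqref{eqn:moves} with $j>k$ already have a dense orbit in the fiber of $a$. Therefore $a\in\cP$.
\end{remark}

\subsection{Examples}

We begin with the non-formal manifold of \cite{MM1}. It is simply connected, it has $b_3=16$, and its second cohomology group has a basis $y,\mathbf{x}_1,\dots,\mathbf{x}_{10}$. According to \cite[Section 3.2]{MM1}, $\mathbf{x}_i\mathbf{x}_j=0$ if $i\neq j$, and the squares $\mathbf{x}_j^2$ span a plane. The remaining generators of $D$ are $y^2$, the ten products $y\,\mathbf{x}_j$, and $p_1$. Hence $\dim D\leq14$ and $\dim P\geq2$, so Theorem \ref{theo:main} applies. We do not know $\cK$ in this case.

We now turn to Joyce's first example, following \cite[Section 12.2]{Joyce}. The group $\Z_2^3$ acts on $T^7=\R^7/\Z^7$ through the involutions
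\begin{align*}
\alpha(x)&=(x_1,x_2,x_3,-x_4,-x_5,-x_6,-x_7),\\
\beta(x)&=(x_1,-x_2,-x_3,x_4,x_5,\tfrac12-x_6,-x_7),\\
\gamma(x)&=(-x_1,x_2,-x_3,x_4,\tfrac12-x_5,x_6,\tfrac12-x_7).
\end{align*}
For $r\in\R_{>0}^7$, set $\theta_i=r_i\,dx_i$. The action preserves the flat $\Gtwo$ structure
$$
\varphi_r=\theta_{123}+\theta_{145}+\theta_{167}+\theta_{246}-\theta_{257}-\theta_{347}-\theta_{356}.
$$
The singular locus of the quotient consists of twelve disjoint $3$-tori, four parallel to each of the coordinate tori with indices $123$, $145$ and $246$. Each has a neighborhood $T^3\times B^4/\{\pm1\}$. Replacing these by $T^3\times Y$, where $Y$ is a disk bundle in $T^*S^2$, gives a simply connected manifold $M$ with $(b_2,b_3)=(12,43)$.

For each $r$, Joyce's construction \cite[Sections 11.5 and 11.6]{Joyce} provides a closed $\Gtwo$ structure on $M$ that equals $\varphi_r$ outside small neighborhoods of the exceptional set, and a torsion-free structure $\widetilde\varphi_r$ cohomologous to it. The resolutions for different values of $r$ form a connected family, so we identify them by diffeomorphisms that are the identity outside those neighborhoods.

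\begin{proof}[Proof of Theorem \ref{theo:joyce}]
Any two of the three coordinate tori above share exactly one direction. Hence, in the $4$-torus that parametrizes the translates of one of them, the translates meeting the fixed locus form a subset of codimension $2$. Its complement is connected, so all the remaining translates define the same class in $H_3(M,\Z)$. We orient them by $\varphi_r$, and denote the three resulting classes by $T_\alpha$, $T_\beta$ and $T_\gamma$. Then
\begin{equation}\label{eqn:periods}
\la[\widetilde\varphi_r],T_\alpha\ra=r_1r_2r_3, \qquad \la[\widetilde\varphi_r],T_\beta\ra=r_1r_4r_5, \qquad \la[\widetilde\varphi_r],T_\gamma\ra=r_2r_4r_6 .
\end{equation}
These numbers take every triple of positive values. In particular, the three classes are linearly independent.

The group $H^2(M,\R)$ is spanned by the Thom classes $\mathbf{x}_1,\dots,\mathbf{x}_{12}$ of the exceptional components $T^3\times S^2$. Their supports are disjoint, and the zero section of $Y$ has self-intersection $-2$. Thus $\mathbf{x}_i\mathbf{x}_j=0$ for $i\neq j$, and
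$$
\mathbf{x}_j^2=-2\,PD[T^3\times\{\mathrm{pt}\}],
$$
where $[T^3\times\{\mathrm{pt}\}]$ is $T_\alpha$, $T_\beta$ or $T_\gamma$, according to the component. Next, $M$ has a metric that is flat outside the pieces $T^3\times Y$ and, on each of them, is the product of a flat metric with a metric on $Y$ that is flat near $\partial Y$. Its Pontryagin form is pulled back from compactly supported $4$-forms on the factors $Y$. So $p_1(M)$ is a linear combination of the classes $\mathbf{x}_j^2$.

It follows that $D$ has basis $PD(T_\alpha),PD(T_\beta),PD(T_\gamma)$, and that $\dim P=40$. If a class $a$ satisfies \eqref{eqn:joyce}, then its periods over $T_\alpha$, $T_\beta$ and $T_\gamma$ are positive. By \eqref{eqn:periods}, there is $r$ such that $\chi(a)=\chi([\widetilde\varphi_r])\in\cK$. If $a$ is also irrational, Theorem \ref{theo:main} shows that $a\in\cP$. The converse is \eqref{eqn:joyce}.
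\end{proof}

\begin{thebibliography}{CHNP}

\bibitem[AK]{AK} M. Amann and V. Kapovitch, \emph{On fibrations with formal elliptic fibers}, Adv. Math. 231 (2012).

\bibitem[AV]{AV} E. Amerik and M. Verbitsky, \emph{Teichm\"uller space for hyperk\"ahler and symplectic structures}, J. Geom. Phys. 97 (2015).

\bibitem[Baz]{Bazaikin} Y. Bazaikin, \emph{A compact nonformal manifold with holonomy $\mathrm{Spin}(7)$}, arXiv:2611.29751.

\bibitem[CKT]{CKT} K. F. Chan, S. Karigiannis and C. C. Tsang, \emph{The $\mathcal{L}_B$-cohomology on compact torsion-free $\Gtwo$ manifolds and an application to `almost' formality}, Ann. Global Anal. Geom. 55 (2019).

\bibitem[CHNP]{CHNP} A. Corti, M. Haskins, J. Nordstr\"om and T. Pacini, \emph{$\Gtwo$-manifolds and associative submanifolds via semi-Fano 3-folds}, Duke Math. J. 164 (2015).

\bibitem[CN1]{CN1} D. Crowley and J. Nordstr\"om, \emph{New invariants of $\Gtwo$-structures}, Geom. Topol. 19 (2015).

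\bibitem[CN2]{CN2} D. Crowley and J. Nordstr\"om, \emph{The classification of 2-connected 7-manifolds}, Proc. Lond. Math. Soc. 119 (2019).

\bibitem[DGMS]{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975).

\bibitem[Don]{Donaldson} S. Donaldson, \emph{Some recent developments in K\"ahler geometry and exceptional holonomy}, Proceedings of the ICM 2018, Vol. I.

\bibitem[FHT]{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Rational homotopy theory}, Graduate Texts in Mathematics 205, Springer, 2001.

\bibitem[HM]{HM} J. Halverson and D. R. Morrison, \emph{On gauge enhancement and singular limits in $\Gtwo$ compactifications of M-theory}, J. High Energy Phys. (2016).

\bibitem[Hau]{Haupt} O. Haupt, \emph{Ein Satz \"uber die Abelschen Integrale 1. Gattung}, Math. Z. 6 (1920).

\bibitem[Joy1]{J1} D. D. Joyce, \emph{Compact Riemannian 7-manifolds with holonomy $\Gtwo$. I}, J. Differential Geom. 43 (1996).

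\bibitem[Joy2]{Joyce} D. D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem[Kap]{Kapovich} M. Kapovich, \emph{Periods of abelian differentials and dynamics}, Contemp. Math. 744 (2020).

\bibitem[MM1]{MM1} L. Mart\'in-Merch\'an, \emph{Compact holonomy $\Gtwo$ manifolds need not be formal}, arXiv:2409.04362.

\bibitem[MM2]{MM2} L. Mart\'in-Merch\'an, \emph{Closed $\Gtwo$ structures on compact manifolds satisfying the known topological obstructions to holonomy $\Gtwo$ metrics}, arXiv:2508.12658.

\bibitem[Mil]{Milnor} J. Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966).

\bibitem[Sul]{Sullivan} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).

\bibitem[Ver]{Verbitsky} M. Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math. 215 (2015).

\bibitem[Wal]{Wall} C. T. C. Wall, \emph{Surgery on compact manifolds}, second edition, American Mathematical Society, 1999.

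\end{thebibliography}

\end{document}
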